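# Existence of rotating and multipolar boson stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein–Klein–Gordon equations have smooth, geodesically complete, asymptotically flat solitons that are not spherically symmetric. Every symmetry class contains infinitely many branches of solitons bifurcating from Minkowski space. They include rotating boson stars of every winding number, static dipolar stars, and static stars with the symmetry of any finite reflection group. If that group has more than one mirror, time translation is the only Killing field. The proof starts from the mechanism behind saddle solutions of the Choquard equation and needs no nondegeneracy hypothesis.

## 1. Introduction

The Einstein–Klein–Gordon equations for a complex scalar field of unit mass are

$$
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=T_{\mu\nu},\qquad \Box_g\Psi=\Psi, \tag{1}
$$

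where

$$
T_{\mu\nu}=\operatorname{Re}(\partial_\mu\Psi\,\partial_\nu\bar\Psi)-\tfrac12g_{\mu\nu}\big(g^{\alpha\beta}\partial_\alpha\Psi\,\partial_\beta\bar\Psi+|\Psi|^2\big).
$$

Let $\eta=\operatorname{diag}(-1,1,1,1)$. A *boson star* of frequency $\omega$ and mass $M$ is a smooth solution of (1) on $\mathbb R\times\mathbb R^3$ with the following properties.

- The metric is globally hyperbolic and geodesically complete, and $\partial_t$ is an everywhere timelike Killing field.
- $\Psi=e^{-i\omega t}\psi(x)$, where $\psi\not\equiv0$ decays exponentially.
- $g_{\mu\nu}=\eta_{\mu\nu}+2M|x|^{-1}\delta_{\mu\nu}+O_2(|x|^{-3/2})$. Here $O_2$ means that the estimate may be differentiated twice.

### 1.1 Previous results

Spherical boson stars were found numerically by Kaup and by Ruffini and Bonazzola [1]. Bizoń and Wasserman [2] proved that a countable family of them exists. To my knowledge, all earlier existence theorems for boson stars of (1) assume spherical symmetry.

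Chodosh and Shlapentokh-Rothman [3] constructed rotating solutions of (1) that contain a black hole. Their Open Problem 1 asks for a continuation of that family. They remark that its limit "would provide the first rigorous construction of a non-spherically symmetric boson star."

Non-spherical stars are known numerically. Rotating stars were computed in [4, 5] and dipolar stars in [6]. Static stars without continuous spatial symmetry were computed by Herdeiro, Kunz, Perapechka, Radu and Shnir [7]. See [8] for a 2026 account and [9] for further recent examples.

The Newtonian limit of (1) is the Choquard equation

$$
-\Delta u+u=\Phi_uu\quad\text{in }\mathbb R^3,\qquad \Phi_u=\frac1{4\pi|\cdot|}*|u|^2. \tag{2}
$$

Its action is $I(u)=\frac12\|u\|^2-\frac14D(u)$, where $\|\cdot\|$ is the $H^1$ norm and $D(u)=\int\Phi_u|u|^2$.

Cingolani, Clapp and Secchi [10] found infinitely many symmetric solutions of (2) when all nonzero orbits of the symmetry group are infinite. For finite reflection groups, a least-action "saddle" solution was constructed by Ghimenti and Van Schaftingen [11] for one mirror, by Xia and Wang for dihedral and polyhedral groups, and by Xia [12] in general.

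Stuart [13] and Rota Nodari [14] continued the radial ground state of (2) to spherical Einstein–Dirac solitons. Their method uses the nondegeneracy of that ground state, which is not known for the non-radial solutions.

### 1.2 New results

Let $O(2)$ act on $\mathbb C=\mathbb R^2$, and let $G\subset O(3)\times O(2)$ be a closed subgroup. A function $u:\mathbb R^3\to\mathbb C$ is *$G$-symmetric* if $u(Ry)=Au(y)$ for all $(R,A)\in G$. Write $H^s_G$ for the real Hilbert space of such functions in $H^s$.

A boson star is *$G$-symmetric* if $\psi$ is $G$-symmetric and $(t,x)\mapsto((\det A)t,Rx)$ is an isometry for every $(R,A)\in G$.

**Theorem 1.** *Suppose $H^1_G\ne\{0\}$. There are numbers $c_k>0$ with $c_k\to\infty$, and for each $k\geq1$ a continuous curve $[0,\varepsilon_k)\ni\varepsilon\mapsto(h_\varepsilon,u_\varepsilon)\in C_0\times H^2_G$, with the following properties.*

*For $0<\varepsilon<\varepsilon_k$, the formulas*

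$$
g^{\mu\nu}=\eta^{\mu\nu}-\varepsilon^2h^{\mu\nu}(\varepsilon x),\qquad \Psi=\varepsilon^2e^{-i\omega t}u(\varepsilon x),\qquad \omega=\sqrt{1-\varepsilon^2}, \tag{3}
$$

*with $(h,u)=(h_\varepsilon,u_\varepsilon)$, define a $G$-symmetric boson star. Its mass is*

$$
M=\frac{\varepsilon}{8\pi}\big(3c_k+o(1)\big)\qquad(\varepsilon\to0).
$$

*The function $u_0$ solves (2), $I(u_0)=c_k$, and $h_0=\Phi_{u_0}\mathrm{Id}$.*

Thus the number of $G$-symmetric stars of frequency $\omega$ with distinct masses tends to infinity as $\omega\uparrow1$. The theorem also gives infinitely many solutions of (2) in each saddle class, where [11, 12] give one.

For a homogeneous polynomial $p\neq0$, let $G_p$ be the group of all $(R,A)$ with $p(Rx)=Ap(x)$. Theorem 1 applies to $G_p$, because $pe^{-|x|^2}\in H^1_{G_p}$.

**Theorem 2.** *The branches of Theorem 1 for $G=G_p$ can be chosen so that the following hold for every $k$ and all sufficiently small $\varepsilon>0$.*

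**(a) Rotating stars.** *Let $m\ge1$, and let $p=(x_1+ix_2)^m$ or $p=x_3(x_1+ix_2)^m$. Then $\Psi$ is $e^{i(m\varphi-\omega t)}$ times a real axisymmetric function, which is respectively even or odd in $x_3$. The Killing fields are spanned by $\partial_t$ and $\partial_\varphi$, and $\partial_t$ is not hypersurface orthogonal. The angular momentum $J$ satisfies $J/M\to m$ as $\varepsilon\to0$.*

**(b) Static multipolar stars.** *Let $W\subset O(3)$ be a nontrivial finite reflection group, and let $p$ be the product of real linear forms defining its mirrors. Then $g$ is static, and $\psi$ is real and odd across every mirror. If there is one mirror, the Killing fields are spanned by $\partial_t$ and the rotation about its normal. Otherwise they are spanned by $\partial_t$ alone.*

**(c) Stars that are neither static nor axisymmetric.** *Let $p=x_1^2+e^{2\pi i/3}x_2^2+e^{4\pi i/3}x_3^2$. Then the Killing fields are spanned by $\partial_t$, which is not hypersurface orthogonal.*

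**(d) Nodal sets.** *In (a) and (b), for $k=1$, the function $\psi$ vanishes exactly where $p$ does, and $\psi/p>0$ elsewhere. In (b) it therefore has exactly $|W|$ nodal domains.*

These results concern $\omega$ near $1$. They do not address stability or the black-hole continuation problem of [3].

### 1.3 Method

The key idea of [12, Proposition 4.1], which goes back to [11], is that distant lumps attract each other by a power law, while their overlap is exponentially small. There this gives a strict energy inequality, and hence compactness at the lowest level of a symmetry class.

We apply the same comparison to *forces*. This gives compactness of solutions at every level (§2). We deduce that (2) has infinitely many critical levels that survive perturbation (§3), and this property replaces nondegeneracy. Passing through compact approximate problems by means of a local Pohozaev identity is in the spirit of Cerami, Devillanova and Solimini [15].

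We then reduce a gauge-fixed Einstein action to finite dimensions near a whole critical set (§4). The gauge condition is recovered from the Bianchi identity (§5), as in the constructions of fluid and elastic bodies in [16, 17].

## 2. Attraction gives compactness

Hardy's inequality shows that $\Phi_u$ and $\nabla\Phi_u$ are bounded by $C\|u\|^2$. It also gives, for $\|u\|\le L$ and $r>0$,

$$
4\pi\Phi_u(y)\le 2L\|u\|_{L^2(B(y,r))}+L^2/r. \tag{4}
$$

The $H^1$ gradient of $I$ is $\nabla I(u)=u-N(u)$, where $N(u)=(1-\Delta)^{-1}(\Phi_uu)$. Since $(-\Delta)^{-1}:L^{6/5}\to L^6$ is bounded, $N$ is a continuous cubic map $L^{12/5}\cap L^3\to H^2$.

For $u\in H^1$, the derivative $N'(u):H^1\to H^2$ is compact. Indeed, multiplication by $\Phi_u\in L^6$ is compact $H^1\to L^2$, and multiplication by $\bar u$ is compact $H^1\to L^{6/5}$.

**Lemma 3.** *Let $L\ge1$, $0\le\delta\le1$ and $|f|\le\mathbf 1_{B(0,L)}$. Suppose that $\|u\|\le L$, that $|u|$ is even, and that*

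$$
-\Delta u+(1+\delta|y|^2-\Phi_u)u=f. \tag{5}
$$

*Then $|u(y)|\le Ce^{-|y|/2}$, with $C$ depending only on $L$.*

*Proof.* All constants depend only on $L$.

*Step 1: there are boundedly many lumps.* Put $\Omega=\{\Phi_u\ge\frac12\}$ and $r=L^2$. By (4),

$$
\int_{B(y,r)}|u|^2\ge L^{-2}\qquad(y\in\Omega). \tag{6}
$$

A maximal $2r$-separated subset of $\Omega$ therefore has $n\le L^4$ points. So $\Omega$ is compact and is covered by $n$ balls of radius $2r$.

*Step 2: decay away from the lumps.* Let $d(y)$ be the distance from $y$ to $\Omega\cup B(0,L)$. Kato's inequality gives

$$
(-\Delta+\tfrac12)|u|\le F:=(\Phi_u-\tfrac12)_+|u|+|f|.
$$

Here $\|F\|_2\le C$, and $F$ is supported in $\{d=0\}$. By comparison, $|u|\le F*\big(e^{-|\cdot|/\sqrt2}/(4\pi|\cdot|)\big)$. The Cauchy–Schwarz inequality yields

$$
|u(y)|\le Ce^{-d(y)/2}. \tag{7}
$$

In particular $u\in H^2$, and all integrals below converge. It remains to bound $b=\max_\Omega|y|$ when $\Omega\ne\emptyset$.

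*Step 3: a gap.* Suppose $b$ is large. After a rotation, $\pm be_1\in\Omega$. The projection of $\Omega$ to the first axis is covered by $n$ intervals of length $4r$. It therefore misses an interval

$$
(s-\ell,s+\ell)\subset(b/2,b),\qquad \ell=\frac b{8(n+1)}.
$$

We may assume $\ell\ge r+1$ and $b\ge2L$.

Let $\theta=\theta(y_1)$ be a translate of a fixed smooth nondecreasing function, with $\theta=0$ for $y_1\le s-1$ and $\theta=1$ for $y_1\ge s+1$. Then $\theta f=0$ and $\theta y_1\ge0$. On the slab $|y_1-s|\le1$ we have $d\ge\ell-1$, and the potential $U=1+\delta|y|^2-\Phi_u$ is positive.

*Step 4: balance of forces.* Multiply (5) by $\theta\,\partial_1\bar u$, take real parts, and integrate by parts:

$$
\int\theta\,\partial_1U\,|u|^2=\int\theta'\big(2|\partial_1u|^2-|\nabla u|^2-U|u|^2\big). \tag{8}
$$

On the slab, $|\nabla u|^2+U|u|^2=\frac12\Delta|u|^2$. By (7), the right side of (8) is at most

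$$
\int\theta'\big(|\nabla u|^2+U|u|^2\big)=\frac12\int\theta'''|u|^2\le Ce^{-\ell/2}\int e^{-d/2}\le Ce^{-\ell/2}.
$$

After symmetrization, the left side of (8) equals

$$
2\delta\int\theta y_1|u|^2+\frac1{8\pi}\iint\frac{(\theta(y_1)-\theta(z_1))(y_1-z_1)}{|y-z|^3}|u(y)|^2|u(z)|^2\,dy\,dz .
$$

Both integrands are nonnegative. By (6), the region $B(be_1,r)\times B(-be_1,r)$ contributes at least $c\,b^{-2}$. Hence

$$
c\,b^{-2}\le C\exp\Big(-\frac b{16(L^4+1)}\Big),
$$

which bounds $b$. ∎

**Corollary 4.** *Let $(u_n,\delta_n,f_n)$ satisfy the hypotheses of Lemma 3 with a fixed $L$. Suppose $\delta_n\to0$ and $f_n\to f$ in $L^2$. Then a subsequence of $(u_n)$ converges in $H^2$ to a solution of (5) with $\delta=0$, and $\delta_n\int|y|^2|u_n|^2\to0$.*

*Proof.* By Rellich's theorem and the uniform decay, a subsequence converges in $L^2\cap L^3$. Hence $N(u_n)$ converges in $H^2$. The decay also gives $\delta_n|y|^2u_n\to0$ in $L^2$. Now use $u_n=N(u_n)+(1-\Delta)^{-1}(f_n-\delta_n|y|^2u_n)$. ∎

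## 3. Critical levels that survive perturbation

The even and odd parts of a $G$-symmetric function are $G$-symmetric. After enlarging $G$, we may therefore assume that it contains $(-\mathrm{Id},1)$ or $(-\mathrm{Id},-1)$, while still $H^1_G\neq\{0\}$. The groups $G_p$ already have this property. Now $|u|$ is even for all $u\in H^1_G$.

By averaging over $G$, the space $C_G=C_c^\infty\cap H^1_G$ is dense in $H^1_G$. It is invariant under dilations, hence infinite dimensional. Put

$$
\Sigma=\{u\in H^1_G:|y|u\in L^2\},\qquad I_\delta(u)=I(u)+\frac\delta2\int|y|^2|u|^2 .
$$

For each $k$ choose a $k$-dimensional subspace $E_k\subset C_G$. Choose $\rho_k\ge k$ such that $I_1(u)\le-1$ whenever $u\in E_k$ and $\|u\|\ge\rho_k$. Let $B_k$ be the closed ball of radius $\rho_k$ in $E_k$. Let $\mathcal P_k$ be the set of odd continuous maps $\gamma:B_k\to\Sigma$ that equal the identity on $\partial B_k$. Define the symmetric mountain pass levels

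$$
c_k(\delta)=\inf_{\gamma\in\mathcal P_k}\max_{B_k}I_\delta\circ\gamma,\qquad c_k=c_k(0).
$$

For fixed $\gamma$, the maximum is continuous and nondecreasing in $\delta$. Hence $c_k(\delta)\to c_k$ as $\delta\downarrow0$. Each $\gamma(B_k)$ meets every small sphere about $0$ in $H^1$, so $c_k>0$.

**Lemma 5.** $c_k\to\infty$.

*Proof.* Fix $L\ge1$. We first construct an odd continuous map $T:\{\|u\|\le L\}\to\mathbb R^n$, with $n=n(L)$, that does not vanish where $D(u)\ge1$.

If $\|u\|\leq L$ and $D(u)\ge1$, then $\Phi_u(y)\ge L^{-2}$ at some point $y$. By (4), $\|u\|_{L^2(B(y,L^4))}\ge L^{-3}$.

Partition $\mathbb R^3$ into congruent cubes, and let $\Pi$ denote averaging on each cube. By Poincaré's inequality we can fix the side length, depending only on $L$, so that $\|u-\Pi u\|_2\le\frac12L^{-3}$.

Let $a_j(u)$, $j\ge1$, list the real and imaginary parts of the coefficients of $u$ against the $L^2$-normalized indicator functions of the cubes. Only boundedly many cubes meet $B(y,L^4)$. So there is $\tau=\tau(L)>0$ such that $D(u)\ge1$ forces $|a_j(u)|>\tau$ for some $j$. By Bessel's inequality, at most $n=\lceil L^2/\tau^2\rceil$ indices satisfy $|a_j(u)|>\tau$. Set

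$$
T(u)=\sum_j\operatorname{sgn}(a_j(u))\,(|a_j(u)|-\tau)_+\,(1,j^{-1},\dots,j^{1-n}).
$$

This map is odd and Lipschitz. Any $n$ of the vectors $(1,j^{-1},\dots,j^{1-n})$ are linearly independent, so $T(u)\ne0$ when $D(u)\ge1$.

Now let $k>\max(n,L)$ and $\gamma\in\mathcal P_k$. The set $\{v\in B_k:\|\gamma(v)\|<L\}$ is a bounded symmetric open neighbourhood of $0$ in $E_k$. By the Borsuk–Ulam theorem, $T\circ\gamma$ vanishes at a point of its boundary. At that point $\|\gamma\|=L$ and $D(\gamma)<1$. Thus $c_k\ge L^2/2-1/4$. ∎

Let

$$
K_k=\{u\in H^1_G:\nabla I(u)=0,\ I(u)=c_k\}.
$$

On $K_k$ we have $\|u\|^2=D(u)=4c_k$. Corollary 4 shows that $K_k$ is compact in $H^2$. The Pohozaev identity $\frac12\|\nabla u\|_2^2+\frac32\|u\|_2^2=\frac54D(u)$ gives

$$
\|u\|_2^2=3c_k\qquad(u\in K_k). \tag{9}
$$

**Proposition 6.** *Let $V\subset C_G$ be finite dimensional, and let $P$ be the $H^1$-orthogonal projection onto $V$. Let $r_n\in C_c^\infty(V)$ be even functions with $r_n\to0$ in $C^1$. Then, along a subsequence, there are $w_n\in H^2_G$ such that*

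$$
\nabla I(w_n)+\nabla r_n(Pw_n)=0 \tag{10}
$$

*and $w_n$ converges in $H^2$ to a point of $K_k$. In particular $K_k\neq\emptyset$.*

*Proof.* Take $n$ large and $0<\delta\le1$. Give $\Sigma$ the norm $\|u\|_\delta^2=\|u\|^2+\delta\||y|u\|_2^2$. The even functional $\tilde I=I_\delta+r_n\circ P$ satisfies

$$
\tfrac14\|u\|_\delta^2=\tilde I(u)-\tfrac14\tilde I'(u)u-r_n(Pu)+\tfrac14\langle\nabla r_n(Pu),Pu\rangle. \tag{11}
$$

So its Palais–Smale sequences are bounded. Since $\Sigma$ embeds compactly in $L^2\cap L^3$, its gradient is the identity plus a compact map. Hence $\tilde I$ satisfies the Palais–Smale condition.

The level $\inf_{\mathcal P_k}\max\tilde I\circ\gamma$ differs from $c_k(\delta)$ by at most $\|r_n\|_\infty$. It is therefore positive, whereas $\tilde I<0$ on $\partial B_k$. By the odd deformation lemma [18, Theorem A.4], there is a critical point $w_{n,\delta}$ at this level.

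By averaging test functions over $G$, we see that $w_{n,\delta}$ solves (5) with

$$
f=-(1-\Delta)\nabla r_n(Pw_{n,\delta}).
$$

This $f$ lies in the fixed finite-dimensional space $(1-\Delta)V\subset C_c^\infty$. It tends to $0$ as $n\to\infty$, uniformly in $\delta$. By (11), $\|w_{n,\delta}\|$ is bounded independently of $n$ and $\delta$.

Apply Corollary 4 as $\delta\to0$ with $n$ fixed. We obtain a solution $w_n$ of (10) with $|I(w_n)-c_k|\le2\|r_n\|_\infty$. Then apply Corollary 4 again as $n\to\infty$. ∎

## 4. The relativistic branches

### 4.1 A gauge-fixed action

Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. We write $a*b$ for a sum of products of components of $a$ and $b$, with coefficients analytic in $g$.

In the fixed Cartesian coordinates let $Z^\alpha=g^{\mu\nu}\Gamma^\alpha_{\mu\nu}$, regarded as a vector field. Define

$$
\mathcal L=\sqrt{|g|}\Big[g^{\mu\nu}\big(\Gamma^\alpha_{\mu\beta}\Gamma^\beta_{\nu\alpha}-\Gamma^\alpha_{\mu\nu}\Gamma^\beta_{\alpha\beta}\big)-\tfrac12Z_\alpha Z^\alpha-g^{\mu\nu}\partial_\mu\Psi\,\partial_\nu\bar\Psi-|\Psi|^2\Big].
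$$

The first term is Einstein's Lagrangian, which differs from $\sqrt{|g|}R$ by a divergence. Under a variation $\delta g_{\mu\nu}=\kappa_{\mu\nu}$,

$$
\delta Z^\alpha=-\kappa^{\mu\nu}\Gamma^\alpha_{\mu\nu}+\nabla_\mu\kappa^{\mu\alpha}-\tfrac12\nabla^\alpha\operatorname{tr}_g\kappa .
$$

Hence $\delta\mathcal L=-\sqrt{|g|}\,\mathcal E^{\mu\nu}\kappa_{\mu\nu}$ up to a divergence, where

$$
\begin{aligned}
\mathcal E_{\mu\nu}&=R_{\mu\nu}-\tfrac12Rg_{\mu\nu}-T_{\mu\nu}-\nabla_{(\mu}Z_{\nu)}+\tfrac12g_{\mu\nu}\nabla_\alpha Z^\alpha-B_{\mu\nu},\\
B_{\mu\nu}&=\Gamma^\alpha_{\mu\nu}Z_\alpha-\tfrac12Z_\mu Z_\nu-\tfrac14g_{\mu\nu}Z_\alpha Z^\alpha .
\end{aligned}\tag{12}
$$

We will also use the standard identity

$$
R_{\mu\nu}-\nabla_{(\mu}Z_{\nu)}=-\tfrac12g^{\alpha\beta}\partial_\alpha\partial_\beta g_{\mu\nu}+\partial g*\partial g. \tag{13}
$$

Insert the ansatz (3). Then $\mathcal L$ is independent of $t$. Put $y=\varepsilon x$ and $S=-\frac12\varepsilon^{-6}\int\mathcal L\,dy$. Using $1+\omega^2g^{00}=\varepsilon^2(1-\omega^2h^{00})$, we find

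$$
S(\varepsilon,h,u)=\int\mathcal A(\varepsilon^2h)(\nabla h,\nabla h)\,dy+\frac12\int\sqrt{|g|}\,Q(u)\,dy, \tag{14}
$$

where

$$
Q(u)=g^{ij}\partial_iu\,\partial_j\bar u+(1-\omega^2h^{00})|u|^2+2\varepsilon\omega h^{0j}\operatorname{Im}(\bar u\,\partial_ju).
$$

Derivatives are now taken in $y$. The coefficients of the quadratic form $\mathcal A(\cdot)$ are analytic near $0$. Formula (14) also makes sense for $\varepsilon\le0$.

### 4.2 Function spaces

Let $X=\{h\in L^6:\nabla h\in H^1\}$, with norm $\|\nabla h\|_{H^1}$, and let $Y=L^2\cap\dot H^{-1}$. We use the same letters for functions with values in symmetric $4\times4$ matrices.

By the Fourier transform, $\Delta:X\to Y$ is an isomorphism. The Sobolev and Hölder inequalities give $X\subset C_0\cap C^{0,1/2}$ and the continuous inclusions

$$
X\cdot X\subset X,\qquad X\cdot H^1\subset H^1,\qquad H^1\cdot H^1\subset L^1\cap L^3\subset Y,\qquad \partial_jH^1\subset Y. \tag{15}
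$$

In particular, a function analytic near $0$ acts analytically from a small ball of $X$ into the Banach algebra $\mathbb R\oplus X$.

Each term in (14) is a coefficient in this algebra times two factors from $\nabla h$, $u$, $\nabla u$ and their conjugates. These factors lie in $H^1$ when $(h,u)\in X\times H^2$. By (15), $S$ is real analytic on a neighbourhood of $\{0\}\times X\times H^2$. Its variational derivatives $E_h$ and $E_u$ are analytic maps into $Y$ and $L^2$ respectively.

For $\varepsilon>0$ they are

$$
E_h=\tfrac12\varepsilon^{-4}\sqrt{|g|}\,\mathcal E,\qquad E_u=-\varepsilon^{-4}\sqrt{|g|}\,e^{i\omega t}(\Box_g\Psi-\Psi).
$$

Letting $\varepsilon\to0$ and using (12)–(14), we obtain at $\varepsilon=0$

$$
(E_h)_{\mu\nu}=-\tfrac14\Delta\hat h_{\mu\nu}-\tfrac12|u|^2\delta^0_\mu\delta^0_\nu,\qquad E_u=-\Delta u+u-h^{00}u. \tag{16}
$$

Here indices are lowered with $\eta$, and $\hat h=h-\frac12(\operatorname{tr}_\eta h)\eta$. The map $h\mapsto\hat h$ is an involution. So at $\varepsilon=0$ the equation $E_h=0$ has the unique solution $h=\Phi_u\mathrm{Id}$. For this $h$ we have $(1-\Delta)^{-1}E_u=\nabla I(u)$.

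An element $(R,A)\in O(3)\times O(2)$ acts by

$$
u\mapsto Au(R^{-1}\cdot),\qquad h\mapsto\Lambda h(R^{-1}\cdot)\Lambda^T,\qquad \Lambda=\operatorname{diag}(\det A,R).
$$

This action preserves $S$. Indeed, $\mathcal L$ is covariant under the linear coordinate change $\Lambda$, and $A(e^{-i\omega t}z)=e^{-i(\det A)\omega t}Az$. Hence $(E_h,E_u)$ maps the fixed subspace $X_G\times H^2_G$ into $Y_G\times L^2_G$. Also $S$ is even in $u$.

### 4.3 Reduction near the critical set

**Proposition 7.** *For each $k$ there is a continuous curve $[0,\varepsilon_k)\ni\varepsilon\mapsto(h_\varepsilon,u_\varepsilon)\in X_G\times H^2_G$ of solutions of $E_h=E_u=0$, with $u_0\in K_k$.*

*Proof.* Write $K=K_k$.

*Step 1: choice of $V$.* The closed convex hull of $K$ is compact. On this hull the operators $N'(u)$ form a norm-compact family of compact operators on $H^1_G$. So there is a finite-dimensional $V\subset C_G$ whose $H^1$-orthogonal projection $P$ satisfies

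$$
\|(1-P)N'(u)\|_{H^1_G\to H^1_G}\le\tfrac12\qquad(u\in\operatorname{conv}K). \tag{17}
$$

If $u,u'\in K$ and $Pu=Pu'$, then $u-u'=(1-P)(N(u)-N(u'))$. By (17), $u=u'$. Thus $P$ is injective on $K$.

*Step 2: the reduction.* Consider the analytic map

$$
\mathcal F(\varepsilon,h,u)=\big(\varepsilon,\ E_h,\ Pu+(1-P)(1-\Delta)^{-1}E_u\big)
$$

from an open subset of $\mathbb R\times X_G\times H^2_G$ to $\mathbb R\times Y_G\times H^2_G$. On the compact set $\tilde K=\{(0,\Phi_u\mathrm{Id},u):u\in K\}$ it equals $(0,0,Pu)$. So it is injective there.

Its derivative is invertible at each point of $\tilde K$. Indeed, $\partial_hE_h:X_G\to Y_G$ is invertible by (16). Eliminating $\varepsilon$ and $h$ leaves the operator $1-(1-P)N'(u)$ on $H^2_G$. This is the identity plus a compact operator, and it is injective by (17).

By the analytic inverse function theorem and compactness, $\mathcal F$ is an analytic diffeomorphism from a neighbourhood $\mathcal U$ of $\tilde K$ onto an open set. We take $\mathcal U$ invariant under $u\mapsto-u$.

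For small $|\varepsilon|$ and for $v$ in a symmetric open neighbourhood $O\subset V$ of $PK$, define

$$
(\varepsilon,h(\varepsilon,v),u(\varepsilon,v))=\mathcal F^{-1}(\varepsilon,0,v),\qquad \sigma_\varepsilon(v)=S(\mathcal F^{-1}(\varepsilon,0,v)).
$$

The function $\sigma$ is analytic in $(\varepsilon,v)$ and even in $v$. At these points we have $E_h=0$, $Pu=v$ and $(1-\Delta)^{-1}E_u\in V$. The chain rule therefore gives

$$
\nabla\sigma_\varepsilon(v)=(1-\Delta)^{-1}E_u. \tag{18}
$$

So critical points of $\sigma_\varepsilon$ give solutions of $E_h=E_u=0$.

*Step 3: critical points exist.* Take $\varepsilon_n\downarrow0$ and an even function $\chi\in C_c^\infty(O)$ equal to $1$ near $PK$. Apply Proposition 6 to

$$
r_n=\chi\,(\sigma_{\varepsilon_n}-\sigma_0).
$$

We get $w_n\to w\in K$ in $H^2$, satisfying (10). Put $v_n=Pw_n$.

For large $n$, the point $(0,\Phi_{w_n}\mathrm{Id},w_n)$ lies in $\mathcal U$. By (10), $(1-P)\nabla I(w_n)=0$, so $\mathcal F$ maps this point to $(0,0,v_n)$. Hence $w_n=u(0,v_n)$, and (18) gives $\nabla I(w_n)=\nabla\sigma_0(v_n)$. Since $\chi=1$ near $v_n$, equation (10) now reads

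$$
\nabla\sigma_{\varepsilon_n}(v_n)=0 .
$$

*Step 4: a curve.* The semianalytic set $\mathcal C=\{(\varepsilon,v):\varepsilon>0,\ \nabla\sigma_\varepsilon(v)=0\}$ has $(0,Pw)$ in its closure. By the curve selection lemma [19], there is a curve $s\mapsto(\varepsilon(s),v(s))$, analytic near $s=0$, which starts at $(0,Pw)$ and lies in $\mathcal C$ for small $s>0$.

The analytic function $\varepsilon(s)$ is strictly increasing for small $s\ge0$. Reparametrize by $\varepsilon$ and apply $\mathcal F^{-1}$. ∎

## 5. Proof of Theorem 1

Take the curve of Proposition 7, and define $(g,\Psi)$ by (3). We shrink $\varepsilon_k$ whenever necessary. Constants may depend on $k$ but not on $\varepsilon$. Regard $q_{\mu\nu}=g_{\mu\nu}-\eta_{\mu\nu}$ as a function of $y$. Then $\|q\|_X=O(\varepsilon^2)$.

**Smoothness.** By (12) and (13), the components of $w=(q,u)$ satisfy a system

$$
g^{ij}\partial_i\partial_jw=F(w,\nabla w),
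$$

where $F$ is smooth and at most quadratic in $\nabla w$. The coefficients $g^{ij}$ are uniformly elliptic and Hölder continuous.

Since $\nabla w\in L^6$, interior $L^p$ regularity [20, Chapter 9] gives $w\in W^{2,3}_{\rm loc}$. It then gives $w\in W^{2,p}_{\rm loc}$ for every finite $p$. Schauder theory gives $w\in C^\infty$.

**The gauge condition.** The Klein–Gordon equation implies $\nabla^\mu T_{\mu\nu}=0$. Take the divergence of $\mathcal E=0$ and use the Bianchi identity:

$$
\nabla^\mu\nabla_\mu Z_\nu+R_\nu{}^\mu Z_\mu+2\nabla^\mu B_{\mu\nu}=0 .
$$

All components are independent of $t$. In the variable $y$ this equation has the form

$$
\partial_i(g^{ij}\partial_jZ_\nu)=\partial q*\partial Z+\partial^2q*Z+\partial q*\partial q*Z .
$$

We have $Z\in H^1$ by (15), and the right side lies in $L^{6/5}$. Multiply by $Z_\nu$, sum over $\nu$, and integrate. In the term containing $\partial^2q$, integrate by parts once. The Hölder and Sobolev inequalities give

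$$
\|\nabla Z\|_2^2\le C\int\big(|\nabla q||Z||\nabla Z|+|\nabla q|^2|Z|^2\big)\le C\big(\|\nabla q\|_3+\|\nabla q\|_3^2\big)\|\nabla Z\|_2^2,
$$

where norms and gradients are Euclidean. Since $\|\nabla q\|_3=O(\varepsilon^2)$, we conclude that $Z=0$. By (12), $(g,\Psi)$ solves (1).

**Decay of the scalar field.** Since $Z=0$, the Klein–Gordon equation is

$$
g^{ij}\partial_i\partial_ju+2i\varepsilon\omega h^{0j}\partial_ju=(1-\omega^2h^{00})u. \tag{19}
$$

It implies $g^{ij}\partial_i\partial_j|u|^2=2Q(u)$. Because $h_\varepsilon\to h_0$ in $C_0$, we have $2Q(u)\ge|u|^2$ outside a ball independent of $\varepsilon$. There we also have $g^{ij}\partial_i\partial_je^{-|y|/2}\le e^{-|y|/2}$.

The functions $u_\varepsilon$ are uniformly bounded and vanish at infinity. The maximum principle gives $|u|^2\le Ce^{-|y|/2}$. The coefficients of (19) are bounded in $C^{0,1/2}$, so Schauder estimates give

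$$
\|u_\varepsilon\|_{C^{2,1/2}(B(y,1))}\le Ce^{-|y|/4}. \tag{20}
$$

**Decay of the metric.** The Einstein equations are equivalent to

$$
R_{\mu\nu}=\operatorname{Re}(\partial_\mu\Psi\,\partial_\nu\bar\Psi)+\tfrac12|\Psi|^2g_{\mu\nu}. \tag{21}
$$

Put $d_0=-i\omega$ and $d_j=\varepsilon\partial_j$. By (13), equation (21) becomes

$$
-\Delta q+\mathcal N(q)=\varepsilon^2\Theta, \tag{22}
$$

where

$$
\mathcal N(q)=(\delta^{ij}-g^{ij})\partial_i\partial_jq+\partial q*\partial q,\qquad
\Theta_{\mu\nu}=2\operatorname{Re}\big(d_\mu u\,\overline{d_\nu u}\big)+|u|^2g_{\mu\nu}.
$$

Let $C^l_\tau$ be the weighted Hölder space with norm

$$
\sup_y\,\langle y\rangle^\tau\big\|q\big(y+\tfrac12\langle y\rangle\,\cdot\,\big)\big\|_{C^{l,1/2}(B(0,1))},\qquad \langle y\rangle=(1+|y|^2)^{1/2}.
$$

We use two standard properties of the Newtonian potential in $\mathbb R^3$.

- $\Delta:C^2_{3/4}\to C^0_{11/4}$ is an isomorphism.
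- If $f\in C^0_{7/2}$, then $(-\Delta)^{-1}f=(4\pi|y|)^{-1}\int f+O_2(|y|^{-3/2})$.

The map $\mathcal N$ is smooth near $0$ and vanishes to second order there, both as a map $C^2_{3/4}\to C^0_{7/2}$ and as a map $X\to Y$. So $-\Delta+\mathcal N$ is a local diffeomorphism at $0$, both from $C^2_{3/4}$ to $C^0_{11/4}$ and from $X$ to $Y$.

By (20), $\Theta$ is bounded in $C^0_{7/2}$. Treating $\Theta$ as given, we obtain a solution of (22) of size $O(\varepsilon^2)$ in $C^2_{3/4}$. This space embeds in $X$, so local uniqueness in $X$ shows that this solution is $q$. Consequently

$$
\|q\|_{C^2_{3/4}}=O(\varepsilon^2),\qquad q=\frac{\mathsf A}{|y|}+O_2(|y|^{-3/2}),\qquad 4\pi\mathsf A=\varepsilon^2\int\Theta+O(\varepsilon^4). \tag{23}
$$

The term of order $|y|^{-2}$ in the equation $Z_\nu=0$ gives $\hat{\mathsf A}_{j\nu}y_j=0$ for all $y$. Hence only $\hat{\mathsf A}_{00}$ can be nonzero, which means $\mathsf A=\mathsf A_{00}\mathrm{Id}$.

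Returning to $x$, we obtain the required expansion of $g$, with $2M=\mathsf A_{00}/\varepsilon$. By (9),

$$
\int\Theta_{00}=\int(2\omega^2+g_{00})|u_\varepsilon|^2\to3c_k .
$$

This proves the mass formula. Also $u_\varepsilon\neq0$, since $u_0\ne0$.

**Global properties.** The metric is uniformly close to $\eta$. Hence $\xi=\partial_t$ is timelike, and causal vectors satisfy $|dx|\le2|dt|$. So the slices $t=\text{const}$ are Cauchy surfaces.

Along a geodesic $\gamma$, both $g(\dot\gamma,\dot\gamma)$ and $g(\dot\gamma,\xi)$ are constant. Therefore

$$
g(\dot\gamma,\dot\gamma)+\frac{2g(\dot\gamma,\xi)^2}{|g(\xi,\xi)|}
$$

is bounded. This quantity is comparable to the squared Euclidean length of $\dot\gamma$, so $\gamma$ is complete.

Finally, the star is $G$-symmetric because $(h_\varepsilon,u_\varepsilon)\in X_G\times H^2_G$. ∎

## 6. Proof of Theorem 2

We use unique continuation in the following form: a solution of $\Delta w=Uw$ on $\mathbb R^3$, with $U$ bounded, is zero if it vanishes on a nonempty open set.

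### 6.1 Consequences of the symmetry

In (a), $G_p$ contains three kinds of elements:

- the rotation by $\vartheta$ about the $x_3$-axis, paired with $e^{im\vartheta}$;
- the reflection $x_2\mapsto-x_2$, paired with complex conjugation;
- the reflection $x_3\mapsto-x_3$, paired with $1$ or $-1$ respectively.

This gives the stated form of $\Psi$ and the Killing field $\partial_\varphi$. The Komar angular momentum is

$$
J=\frac1{8\pi}\int T^0{}_\varphi\sqrt{|g|}\,dx=\frac m{8\pi}\int\operatorname{Im}(\bar\Psi\,\nabla^0\Psi)\sqrt{|g|}\,dx=\frac{m\varepsilon}{8\pi}\big(\|u_0\|_2^2+o(1)\big).
$$

By (9), $J/M\to m$.

In (b), $G_p$ contains the identity paired with conjugation. So $\psi$ is real and $g_{0j}=0$. It also contains $(R,\det R)$ for every $R\in W$, so $\psi$ is odd across each mirror. If there is one mirror, $G_p$ contains the rotations about its normal.

In (c), $G_p$ contains the coordinate sign changes paired with $1$. It also contains a cyclic permutation of the coordinates paired with $e^{2\pi i/3}$. Hence $u_0$ vanishes on the line $y_1=y_2=y_3$.

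### 6.2 Killing fields

Let $\mathfrak s\subset\mathfrak{so}(3)$ be the Lie algebra of rotations preserving $|u_0|^2$. We claim that, for small $\varepsilon$, the space of Killing fields of $g$ has dimension at most $1+\dim\mathfrak s$.

Use the coordinates $(\tau,y)=\varepsilon(t,x)$. By (23), the metric $\varepsilon^2g$ converges to $\eta$ in $C^2$. By (20) and (21), the scalar curvature of $g$ satisfies

$$
\varepsilon^{-4}R=g^{\mu\nu}\operatorname{Re}\big(d_\mu u\,\overline{d_\nu u}\big)+2|u|^2\longrightarrow|u_0|^2\quad\text{in }C^1 .
$$

Suppose there are $l$ independent Killing fields along a sequence $\varepsilon\to0$. Choose them so that their 1-jets at the origin are orthonormal.

Along each coordinate ray, the 1-jet of a Killing field solves a linear ODE whose coefficients are given by the connection and the curvature. So a subsequence converges locally uniformly to $l$ independent Killing fields of $\eta$. Killing fields annihilate $R$, so the limits annihilate $|u_0|^2$.

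Write such a limit as

$$
(\alpha+\beta\cdot y)\partial_\tau+(\gamma+\tau\beta+\nu\times y)\cdot\nabla .
$$

The function $|u_0|^2$ is nonzero and decays, so no nonzero constant vector field annihilates it. The coefficient of $\tau$ therefore gives $\beta=0$. Since $|u_0|^2$ is even, the terms in $\gamma$ and $\nu$ have opposite parity and vanish separately. Thus $\gamma=0$ and $\nu\in\mathfrak s$, which proves the claim.

In all three cases $u_0$ vanishes on a line through the origin. So $|u_0|$ is not radial. Since $\mathfrak{so}(3)$ has no two-dimensional subalgebra, $\dim\mathfrak s\le1$. This determines the Killing fields in (a), and in (b) with one mirror.

Suppose $\dim\mathfrak s=1$ in one of the remaining cases.

- In (b), some mirror is not perpendicular to the axis of $\mathfrak s$. Its rotated copies cover an open set, on which $u_0=0$. This contradicts unique continuation.
- In (c), the axis would be invariant under all sign changes and under the cyclic permutation. No such line exists.

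So $\mathfrak s=0$ in these cases.

### 6.3 The field $\partial_t$ is not hypersurface orthogonal in (a) and (c)

A hypersurface-orthogonal timelike Killing field is an eigenvector of the Ricci tensor. If $\partial_t$ is hypersurface orthogonal, (21) shows that $\operatorname{Re}(\partial_t\Psi\,d\bar\Psi)$ is proportional to $g(\partial_t,\cdot)$. That is,

$$
-\varepsilon\,g_{00}\operatorname{Im}(\bar u\,\partial_ju)=\omega\,g_{0j}|u|^2=O(\varepsilon^2).
$$

If this holds along a sequence $\varepsilon\to0$, then $\operatorname{Im}(\bar u_0\nabla u_0)=0$. So $u_0$ has a constant phase $e^{i\alpha}$ on some ball. Unique continuation, applied to $\operatorname{Im}(e^{-i\alpha}u_0)$, shows that $u_0$ takes values in $e^{i\alpha}\mathbb R$.

But in (a) and (c) the range of $u_0$ is invariant under multiplication by a non-real number. This forces $u_0=0$, a contradiction.

### 6.4 Nodal sets for $k=1$

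In (a) and (b), put $\zeta=p/|p|$ on $\{p\ne0\}$. Every $u\in H^2_G$ vanishes on $\{p=0\}$. Elsewhere $u=\zeta a$, where $a$ is real and invariant under the spatial action of $G$. This action is transitive on the components of $\{p\ne0\}$. We need two observations.

**(i)** The functions $u^\pm=u\mathbf 1_{\{\pm a>0\}}$ belong to $H^1_G$, with gradients $\mathbf 1_{\{\pm a>0\}}\nabla u$. To see this, first replace $u$ by $(1-\tau/|u|)_+u$, which has compact support in $\{a>0\}\cup\{a<0\}$. Then let $\tau\downarrow0$.

**(ii)** If $u=\zeta a\not\equiv0$ solves (2) or (19) and $a\ge0$, then $a>0$ on $\{p\ne0\}$. Indeed, multiply the equation by $\bar\zeta$ and take real parts. This gives a real linear elliptic equation for $a$ with smooth coefficients on $\{p\neq0\}$. The strong maximum principle and transitivity give the claim.

We first treat $u_0$. Write $\partial B_1=\{\pm e\}$ and take $w\in C_G\setminus\{0\}$. After changing the sign of $w$ if necessary, the segment $[w,e]$ avoids $0$. For large $T$, consider the polygonal path $0\to Tw\to Te\to e$. We have $I\le0$ on its last two segments, and its odd extension belongs to $\mathcal P_1$. Hence

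$$
c_1\le\max_{s\ge0}I(sw)=\frac{\|w\|^4}{4D(w)}.
$$

By density this holds on $H^1_G\setminus\{0\}$. Equality holds at $u_0=\zeta a_0$.

By (i), $\zeta|a_0|=u_0^+-u_0^-$ has the same norm and the same value of $D$ as $u_0$. So it also minimizes the quotient, and therefore solves (2). By (ii), $a_0$ has no zero in $\{p\ne0\}$. By transitivity it has one sign. Replacing $u_\varepsilon$ by $-u_\varepsilon$ if necessary, we have $a_0>0$.

Now write $u_\varepsilon=\zeta a_\varepsilon$. Since $u_\varepsilon\to u_0$ uniformly, $\mathbf 1_{\{a_\varepsilon<0\}}\to0$ almost everywhere. Testing $E_u=0$ with $u_\varepsilon^-$ gives $\int\sqrt{|g|}\,Q(u_\varepsilon^-)=0$. Since $h_\varepsilon\to\Phi_{u_0}\mathrm{Id}$ uniformly,

$$
(1-o(1))\|u_\varepsilon^-\|^2\le\int\Phi_{u_0}|u_\varepsilon^-|^2\le C\big\|\Phi_{u_0}\mathbf 1_{\{a_\varepsilon<0\}}\big\|_6\,\|u_\varepsilon^-\|^2=o(1)\|u_\varepsilon^-\|^2 .
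$$

Thus $u_\varepsilon^-=0$ for small $\varepsilon$, and (ii) gives $a_\varepsilon>0$ on $\{p\ne0\}$. In (b), the components of this set are the $|W|$ chambers of $W$. ∎
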